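\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ntname}{Theorem}
\newtheorem*{ntthm}{\ntname}
\newenvironment{namedthm}[1]{\renewcommand{\ntname}{#1}\begin{ntthm}}{\end{ntthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\no}{\mathbf{No}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
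\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\anexp}{\mathrm{an},\exp}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\LM}{LM}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{tr.deg}

\title[An Ax--Schanuel theorem for omega-series]{An Ax--Schanuel theorem for omega-series, and the definable surreal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C64, 12H05, 16W60, 26A12}
\keywords{surreal numbers, transseries, composition, functional transcendence}

\begin{document}

\begin{abstract}
Berarducci and Mantova showed that every omega-series can be evaluated at every positive infinite surreal number. We prove a sharp inequality of Ax--Schanuel type for these values. It bounds the number of relations that do not come from identities in one variable, from the exponential, or from generalized power series in finitely many variables. We then use it to describe the first order theory of the surreal numbers with all omega-series on their whole domain. This structure is weakly o-minimal, it is model complete in a suitable language, and the omega-series form an elementary substructure. The composition theorem thereby acquires a converse: the functions of a positive infinite variable definable with real parameters are exactly the omega-series.
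\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Transseries serve to describe germs of real functions, but most of them diverge and single out no germ. On Conway's field $\no$ of surreal numbers this defect disappears. Let $\T=\R\langle\!\langle\omega\rangle\!\rangle$ be the field of \textbf{omega-series}, generated inside $\no$ from $\R$ and $\omega$ by $\exp$, $\log$ and infinite sums. It contains the LE-series and the EL-series. The main theorem of Berarducci and Mantova \cite{BM19} gives a composition $\T\times\no^{>\R}\to\no$, which we write $(f,u)\mapsto f(u)$, so that each omega-series is a function on the positive infinite numbers. They suggest that these functions should have a good model theory, and in particular that their restrictions to half-lines could generate an o-minimal structure.

Later work has clarified the behaviour of one such function at a time. Bagayoko \cite{Bag} proved that $\T^{>\R}$ is a group under composition. Bagayoko and Mantova \cite{BagM} studied the domain of convergence of the Taylor series. Mantova \cite{Man} proved monotonicity, the intermediate value property and a sharp Taylor approximation. Here we ask which relations can hold between the values of several omega-series at several points, and which sets they define together.

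Two sources of relations are evident. The first is composition itself: if $v=g(u)$, then $f(v)=(f\circ g)(u)$. We therefore take points in distinct orbits of $\T^{>\R}$. The second consists of the functional equation of $\exp$ and the identities between formal power series, such as the five-term relation of the dilogarithm. To account for it, let the \textbf{explicit closure} $\gen{S}$ of $S\subseteq\no$ be the least field containing $\R\cup S$ and closed under $\exp$, $\log$ and generalized power series in finitely many elements (Definition \ref{def:f}). This turns out to be a pregeometry, whose dimension we denote by $\dim$. Let $\rk(u_1,\dots,u_r)$ be the rank of the vectors $(Du_1,\dots,Du_r)$, where $D$ ranges over the strongly linear derivations of $\no$ compatible with $\exp$.

\begin{namedthm}{Theorem \ref{thm:AS}}
Let $u_1,\dots,u_r>\R$ lie in distinct orbits of $\T^{>\R}$, and let $S_1,\dots,S_r$ be finite subsets of $\T$ containing $\omega$. Then
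\[
\dim\bigl(S_1(u_1)\cup\dots\cup S_r(u_r)\bigr)\ \geq\ \sum_{i=1}^r(\dim S_i-1)+\rk(u_1,\dots,u_r),
\]
and $\rk(u_1,\dots,u_r)\geq\min(r,2)$. For all $S_1,\dots,S_r$ there are points at which both inequalities are equalities.
\end{namedthm}

For instance, let $f_1,\dots,f_r$ be omega-series outside $\gen{\omega}$, such as $\sum_n e^{-\omega^n}$, with $r\geq2$. Then the numbers $u_i$ and $f_i^{(k)}(u_i)$, for all $k\in\N$, satisfy at most $r-2$ independent algebraic relations altogether (Corollary \ref{cor:alg}).

This scarcity of relations makes the first order theory accessible. Let $\NN_0$ be the ordered field $\no$ with the restricted analytic functions, $\exp$, $\log$ and a predicate for the ring $\OO$ of finite numbers. Let $\NN$ be its expansion by all omega-series, on the whole of $\no^{>\R}$, and by the uniformly convergent generalized power series of Definition \ref{def:series}. The latter include all formal real power series in infinitesimal arguments.

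\begin{namedthm}{Theorem \ref{thm:main}}
The structure $\NN$ is model complete, weakly o-minimal and exponentially bounded, and $\T$ is an elementary substructure. A function $\no^{>\R}\to\no$ is definable in $\NN$ with real parameters if and only if it is an omega-series.
\end{namedthm}

The word ``weakly'' cannot be dropped, since $\no^{>\R}$ has no infimum. The same proof gives o-minimality for the restrictions to half-lines (Remark \ref{rem:restricted}).

Our transcendence argument follows Ax \cite{Ax} in using Lie derivatives of differential forms. The derivations it needs are built from paths, as in \cite{Sch,BM18}, but we also use finite paths, which give derivations that fail to respect $\exp$ in a controlled way. The passage from a Schanuel inequality to strong subfields is modelled on \cite{Zil,Kir}, and the idea that transcendence can force tameness appears, for smooth real functions, in \cite{LeG}. We extend embeddings one truncation at a time, after Mourgues and Ressayre \cite{MR}; see \cite{Fre} for recent work in this direction. Exponentials are treated as in \cite{DMM}. For power series alone, the closest earlier results are the o-minimality theorems of Lipshitz and Robinson \cite{LR} in the formal case and of van den Dries and Speissegger \cite{DS} in the convergent generalized case. What we need about such series is isolated in an extension lemma, whose proof is deferred to Section \ref{sec:ext}.

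We do not know whether model completeness survives if the generalized power series are removed from the language. Nor do we know whether the two theorems extend to hyperseries.

\section{Preliminaries}

We work in NBG and call a class \textbf{small} if it is a set. First order assertions about $\no$ are to be read one formula at a time.

\subsection{Surreal numbers and omega-series}

We use the notation of \cite{BM19}. Thus $\no=\R((\M))$ with $\M=\exp(\J)$, the purely infinite part of $z$ is $z^\uparrow\in\J$, and $\LM z$ is the leading monomial. For $\n\in\M$ we split $z=z_{\succ\n}+z_{\preceq\n}$ into a \textbf{truncation} and a \textbf{tail}. The \textbf{length} of $z$ is the reverse order type of $\supp z$. If $G\subseteq\M$ is a convex subgroup, $z\preceq G$ means that $z\preceq\m$ for some $\m\in G$, while $z\prec G$ means that $z\prec\m$ for all $\m\in G$. We put $\ell_n=\log_n\omega$. The \textbf{rank} of an omega-series is its exponential rank \cite{BM19}: it is zero for $0$ and the $\ell_n$, and otherwise exceeds the ranks of the logarithms of its monomials.

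A \textbf{path} in $z$ is a finite or infinite sequence of terms $(t_0,t_1,\dots)$ in which $t_0$ is a term of $z$ and $t_{i+1}$ is a term of $\log^\uparrow t_i:=\log\LM t_i$. The numbers $\log^\uparrow t_i$ that arise in this way are the \textbf{exponents} of $z$.

\begin{fact}\label{fact}
We rely on the following results.
\begin{enumerate}
\item $\no$ is an elementary extension of $\R_{\anexp}$ \cite{DE}. With $\log$ in the language, its theory is o-minimal, has universal axioms and eliminates quantifiers \cite{DMM}, and it has analytic cell decomposition \cite{DM}. Its expansion by a proper convex subring closed under $\exp$ eliminates quantifiers and is weakly o-minimal \cite{DL}.
\item \cite{BM18} For every $u>\R$, some $\log_k u$ has the form $\lambda+\eps$ with $\lambda$ log-atomic and $\eps\prec1$. In every infinite path, $t_{i+1}$ is eventually the last term of $\log^\uparrow t_i$ and has coefficient $\pm1$ (axiom T4).
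\item \cite{BM19,Bag} Each map $f\mapsto f(u)$ is a strongly linear embedding of ordered exponential fields. Composition is associative and $\T^{>\R}$ is a group. The derivation $\partial f=f'$ has kernel $\R$.
\item \cite{Man} For $0\neq f\prec1$ in $\T$ let $q_f=|f'/f|+1/\omega$. Then $f'\prec1$ and $q_{f'}\preceq q_f\prec\log^2|f|$, and $q_f\asymp1/\omega$ if $f\succeq\omega^{-n}$ for some $n$. If $u>\R$ and $q_f(u)\delta\prec1$, then for every $l$
\[
f(u+\delta)-\sum_{i<l}\frac{f^{(i)}(u)}{i!}\delta^i\ \preceq\ f^{(l)}(u)\delta^l\ \preceq\ f(u)\,(q_f(u)\delta)^l .
\]
\end{enumerate}
\end{fact}

\subsection{Sums of finite rank}

\begin{defn}\label{def:f}
A finite tuple $\mu$ of positive numbers is \textbf{independent} if the $\log\LM\mu_i$ are linearly independent over $\R$. We then write $\R((\mu))$ for the field of all sums $\sum_\alpha r_\alpha\mu^\alpha$, with real coefficients and real exponents, in which the monomials $(\LM\mu)^\alpha$ are reverse well-ordered. A field $E\supseteq\R$ is \textbf{f-closed} if it contains $\R((\mu))$ for every independent $\mu$ in $E$. The \textbf{explicit closure} $\gen{S}$ is the least f-closed field that contains $S$ and is closed under $\exp$ and $\log$. We write $A\gen{x}$ for $\gen{A\cup\{x\}}$.
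\end{defn}

By Neumann's lemma $\R((\mu))$ is a strongly linear image of a Hahn field, so it is f-closed and spherically complete. Any $x$ outside it has a closest element $z$ in it, and then $(\mu,|x-z|)$ is independent. Hence \emph{every finite subset of an f-closed field $E$ lies in some $\R((\mu))\subseteq E$, where $\mu$ may be chosen to extend a given independent tuple of $E$}. In particular, f-closed fields are closed under real powers and under power series in infinitesimals.

\subsection{Truncations}

Given $x,y$ and $\n$, we can cut $x$ into finitely many consecutive segments $x_i$ and find truncations $y_i$ of $y$ such that
\begin{equation}\label{eq:prod}
(xy)_{\succ\n}=\sum_i x_iy_i,\qquad \supp x_i\cdot\supp y_i\succ\n,\qquad x_i(y-y_i)\preceq\n .
\end{equation}
Indeed, the truncation $y_{\succ\n/\m}$ shortens as $\m$ descends through $\supp x$, so it takes finitely many values. Thus truncation closed sets generate truncation closed rings \cite{MR}.

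Let $R\supseteq\R$ be a truncation closed ring whose monomials form a group $\Gamma$ closed under real powers, and let $H$ be a convex subgroup of $\M$. An \textbf{$(R,H)$-sum} is a sum
\[
z=\sum_{\alpha\in S,\ L\in\N^p}c_{\alpha,L}\,\m^\alpha\eps^L ,
\]
where $c_{\alpha,L}\in R\cap\R((H))$, $\m$ is a tuple in $\Gamma$, $\eps$ is a tuple in $R$ with $\eps_i\prec H$, and the cosets $\m^\alpha H$ for $\alpha\in S$ are reverse well-ordered, each occurring finitely often.

\begin{lem}\label{lem:trunc}
Let $z$ be as above, let $G$ be the convex subgroup generated by $H$ and the supports of the $\eps_i$, and let $\n\in\M$. Then $z=z^++z^0+z^-$, where $z^+$ collects the terms with $\m^\alpha G\succ\n$, $z^-$ is an $(R,H)$-sum with all terms $\prec\n$, and $z^0$ is a polynomial over $R$ in $(R,H)$-sums for which the natural sum of the lengths of the $\eps_i$ is smaller.
\end{lem}

\begin{proof}
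Each term is supported in $\m^\alpha G$. Put those with $\m^\alpha G\prec\n$ into $z^-$. If $\eps=0$, finitely many terms remain and their sum is in $R$. Otherwise $G$ is generated by the supports of the $\eps_i$. So some $\eps_i$ has a tail $\delta\neq0$ such that $\m^\alpha\delta^l/\n\prec H$ for some $l$ and all remaining $\alpha$. Write $\eps_i=(\eps_i-\delta)+\delta$ and expand. The terms of degree at least $l$ in $\delta$ go into $z^-$, and the others form $z^0$.
\end{proof}

By induction and \eqref{eq:prod}, the truncations of $z$ are polynomials over $R$ in the sums produced by this procedure. Taking $H=\{1\}$ and iterating, we see that the f-closure of $R$ is truncation closed and has the same monomials as $R$.

For a convex subgroup $G$, the \textbf{$G$-coefficients} of $z$ are the parts supported in $G$ of the numbers $z/\m$, for $\m\in\supp z$.

\begin{lem}\label{lem:coeff}
Let $K\subseteq\R((G))$ be an f-closed field containing $\Gamma\cap G$. The elements of $\R((\Gamma))$ whose $G$-coefficients lie in $K$ form an f-closed field.
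\end{lem}

\begin{proof}
Write $\Gamma=(\Gamma\cap G)\times\Gamma'$, compatibly with real powers. The elements in question form the field $K((\Gamma'))$. In a sum $\sum r_\alpha\mu^\alpha$, write $\mu_i=c_i\m_i(1+\eps_i)$ with $c_i\in K$, $\m_i\in\Gamma'$ and $\eps_i\prec G$. Each $G$-coefficient of the sum is then a polynomial in coefficients of the $\eps_i$ and in sums of finite rank of power products of the $c_i$.
\end{proof}

\begin{defn}
A \textbf{ground field} is a small truncation closed field $A$ with $\gen{A}=A$. A number $y\notin A$ is \textbf{next} over $A$ if it has no last term and its proper truncations lie in $A$. It is \textbf{nested} over $A$ if there are infinite monomials $y=y_0,y_1,\dots$ outside $A$ with $\log y_i=z_i\pm y_{i+1}$, where $z_i\in A$ is a truncation of $\log y_i$.
\end{defn}

In both cases $A\gen{y}$ is a ground field. It is obtained from $A[y]$, respectively $A[y_0^\R,y_1^\R,\dots]$, by alternately taking f-closures and adjoining the exponentials of purely infinite elements. In particular, its log-atomic elements lie in $A$ in the first case, and are definable from $A\cup\{y\}$ in $\no_{\anexp}$ in the second.

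\begin{lem}\label{lem:dev}
Let $A$ be a ground field and $x_0\notin A$. After finitely many steps $x_{i+1}=\log|x_i-z_i|$, with $z_i\in A$ a truncation of $x_i$, one of the following holds: $x_i$ has a truncation $y$ that is next over $A$, or $x_i-z_i\asymp y$ for some $y$ nested over $A$. Then $x_i$, respectively $|x_i-z_i|$, has the same cut over $A$ as $y$.
\end{lem}

\begin{proof}
The shortest truncation of $x_i$ outside $A$ is either next, or of the form $z_i+r\n_i$ with $\n_i\notin A$. In the second case $x_{i+1}^\uparrow=\log\n_i\notin A$. If this case always occurs, the $\n_i$ are the monomials of a path, and by T4 they are eventually nested. The last assertion holds because $A$ is truncation closed.
\end{proof}

\section{Forms and derivations}

\subsection{Differential forms}

A \textbf{form} is a formal sum $\sum\m\otimes\gamma_\m$ with reverse well-ordered support and coefficients in the real vector space $\J$. Forms make up a vector space over $\no$. For $x=\sum x_\m\m$ put
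\[
dx=\sum\m\otimes x_\m\log\m .
\]
The map $d$ is strongly linear and obeys the usual rules for products and real powers. Let $\Omega^1(E)$ be the span over $\no$ of the $dx$ with $x\in E$. If $\mu$ is independent, the forms $d\mu_i/\mu_i$ have linearly independent leading terms. They are therefore a basis of $\Omega^1(\R((\mu)))$, in which $dx$ is computed termwise. It follows that if $E$ is f-closed, then $dx\in\Omega^1(E)$ only for $x\in E$, and linear dependence of $E$-linear combinations of the $dx$, $x\in E$, can be tested over $E$.

A \textbf{derivation} on an f-closed field $E$ will mean a linear map $D:\Omega^1(E)\to\no$. We write $\gen{\theta,D}$ for its values and $Dx=\gen{dx,D}$. Every strongly linear derivation compatible with real powers is one. If $DE\subseteq E$, the \textbf{Lie derivative}
\[
L_D(a\,dx)=Da\,dx+a\,d(Dx)\qquad(a,x\in E)
\]
is well defined, as one checks in a basis $d\mu_i/\mu_i$ using the symmetry of second derivatives. It satisfies $\gen{L_D\theta,D'}=D\gen{\theta,D'}-\gen{\theta,[D,D']}$. When we use $L_D$, we tacitly extend $D$ to a small field that is stable under it and contains the coefficients involved. We say that $\theta$ is \textbf{torsion} for $D$ if the $L_D^k\theta$ are linearly dependent.

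Put $\rho_x=de^x/e^x-dx$. This is $\R$-linear in $x$ and vanishes for finite $x$. Let $\Omega$ be the quotient of $\Omega^1(\no)$ by the span of all the $\rho_x$, and let $\Omega(E)$ be the image of $\Omega^1(E)$. If all $\gen{\rho_x,D}$ are real, then $L_D\rho_x=0$, so $L_D$ acts on $\Omega$.

\begin{lem}\label{lem:omega}
Let $E$ be small, f-closed and closed under $\log$. The kernel of $\Omega^1(E)\to\Omega$ is spanned by the $\rho_{\log x}$ with $x\in E^{>0}$. If moreover $E=\gen{E}$ and $x\notin E$, then $dx\notin\Omega(E)$.
\end{lem}

\begin{proof}
It suffices to show that a derivation $D$ on $E$ compatible with $\log$ extends to such a derivation on a field of the same kind containing a given $x$, and that $Dx$ can be prescribed if $x\notin E=\gen{E}$. Since $\log(1+\eps)$ is a power series, closure under $\log$ and compatibility with it need only be checked on elements whose leading monomials generate all the others.

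If $g\in E$ and $e^g\notin E$, then $e^g$ has a new leading monomial, and we put $De^g=e^gDg$. So assume $x\notin E=\gen{E}$. Let $x_0=x$. As long as $x_i$ has a closest element $z_i\in E$, put $w_i=|x_i-z_i|$ and $x_{i+1}=\log w_i$. If some $x_i$ has no closest element, the f-closure of $E(x_i)$ has no new leading monomial, and $Dx_i$ can be chosen freely. Otherwise every $w_i$ has a new leading monomial and $1\prec w_{i+1}\preceq\log w_i$. A relation $\prod_{l\geq i}w_l^{r_l}\asymp a\in E$ with $r_i\neq0$ would give, on taking logarithms, an element of $E$ comparable to $w_{i+1}$. So the $dw_i$ are independent over $\Omega^1(E)$. We choose $Dw_0$ freely and define $Dw_{i+1}$ from $\log w_i=z_{i+1}\pm w_{i+1}$.
\end{proof}

Thus explicit closure is a pregeometry, and $\dim S$ is the dimension of the span of $dS$ in $\Omega$.

\subsection{Derivations from paths}

We consider two kinds of families of weighted paths.
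\begin{itemize}
\item For $N\in\N$, let $\PP_N$ consist of the finite paths in omega-series whose last term is not a real multiple of an $\ell_n$ with $n\geq N$. Put $w(t_0,\dots,t_k)=t_0\cdots t_k$.
\item For an infinite path $\tau=(q_i)$, let $\PP_\tau$ consist of the paths $(t_i)$ such that $(t_k,t_{k+1},\dots)=(q_l,q_{l+1},\dots)$ for some $k,l$. Put $w=t_0\cdots t_{k-1}/(q_0\cdots q_{l-1})$.
\end{itemize}

\begin{lem}\label{lem:paths}
Fix one of these families.
\begin{enumerate}
\item Let $P=(t_i)$ and $Q=(s_i)$ belong to it, with $t_0\prec s_0$. Then $w(P)\prec w(Q)$, unless $t_1$ exists and is a term of $\log^\uparrow s_0$.
\item The weights of its paths in a given number are summable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is clear if $t_1$ does not exist. Otherwise $w(P)/w(Q)\preceq t_1^2\,t_0/s_0$. If $t_1$ is not a term of $\log^\uparrow s_0$, then $t_1\preceq\log^\uparrow s_0-\log^\uparrow t_0$, so $t_1^2\prec s_0/t_0$.

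(2) Call $x$ good if the assertion holds for $x$. We claim that $x$ is good if and only if $\log^\uparrow t$ is good for every term $t$ of $x$. Necessity is clear. For sufficiency, suppose that $P_0,P_1,\dots$ are distinct paths in $x$ with weakly increasing weights. We may assume that their first terms strictly decrease. By (1), deleting these terms leaves paths in the logarithm of the first monomial of $P_0$. Their weights strictly increase, a contradiction. For $\PP_N$ the assertion now follows by induction on rank.

For $\PP_\tau$, a bad number yields an infinite path $(t_i)$ in which $t_{i+1}$ is the largest term of $\log^\uparrow t_i$ with bad $\log^\uparrow$. By T4 we may assume that $\log^\uparrow t_i=z_i+t_{i+1}$ with $z_i$ good, for all $i$. Apart from $(t_1,t_2,\dots)$, each path in $\log^\uparrow t_0$ branches off into some $z_i$, and for fixed $i$ the weights are summable. If $s$ is a term of $z_i$, then $\log^\uparrow s$ is good, so $t_{i+2}$ is not one of its terms. By (1), the paths branching at $i+2$ or later have smaller weight than those branching at $i$. So $\log^\uparrow t_0$ is good, a contradiction.
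\end{proof}

Let $\chi:\J\cap\T\to\R$ be linear and zero on all but finitely many $\ell_n$. Summing over the paths in $x\in\no$ and in $f\in\T$ respectively, we define
\[
\partial_\tau x=\sum_{P\in\PP_\tau}w(P),\qquad
\delta_\chi f=\sum_{(t_0,\dots,t_k)}t_0\cdots t_k\,\chi(\log^\uparrow t_k).
\]
These maps are strongly linear. For purely infinite $\gamma$ they satisfy $\partial_\tau e^\gamma=e^\gamma\partial_\tau\gamma$ and $\delta_\chi e^\gamma=e^\gamma(\delta_\chi\gamma+\chi(\gamma))$. They are therefore derivations, with
\[
\gen{\rho_x,\partial_\tau}=0,\qquad\gen{\rho_x,\delta_\chi}=\chi(x^\uparrow).
\]
For $\tau=(\ell_n)$ we recover $\partial$ on $\T$. By Lemma \ref{lem:paths}(1), if a monomial $\n$ has exactly one path in $\PP_\tau$, then
\begin{equation}\label{eq:hardy}
x\prec\n\ \Longrightarrow\ \partial_\tau x\prec\partial_\tau\n\neq0 .
\end{equation}
Induction on rank gives the \textbf{chain rule}: a strongly linear derivation $D$ satisfies $Df(u)=f'(u)Du$ provided that it kills $\rho_{\gamma(u)}$ for every exponent $\gamma$ of $f$ and for $\gamma=\ell_n$, $n\geq1$.

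\begin{lem}\label{lem:twist}
Let $W\subseteq\J$ be a small subspace containing all $\ell_n$, but not all exponents of $g\in\T$. Then $\delta_\chi g\neq0$ for some $\chi$ vanishing on $W$.
\end{lem}

\begin{proof}
Consider the finite paths in $g$ whose last exponent is not in $W$. It suffices to show that only one has maximal weight up to $\asymp$. Two such paths would first differ at terms $t_i\prec s_i$. By Lemma \ref{lem:paths}(1) we could replace $t_i$ by $s_i$ in the first path and keep its later terms, which would increase its weight.
\end{proof}

\begin{prop}\label{prop:two}
Let $u>\R$ and $v\notin\T(u):=\{f(u):f\in\T\}$. Then $Du=0\neq Dv$ for some linear combination $D$ of the $\partial_\tau$.
\end{prop}

\begin{proof}
We may assume $u=\lambda+\eps$ as in Fact \ref{fact}(2). Let $\sigma$ be the infinite path in $\lambda$, so $\partial_\sigma u\asymp\partial_\sigma\lambda$. Suppose that $v$ lies in the common kernel $E$ of the derivations $(\partial_\sigma u)\partial_\tau-(\partial_\tau u)\partial_\sigma$. This field contains $\T(u)$ and is closed under $\log$. It suffices to find $w\in E$ with $\partial_\sigma w\prec\partial_\sigma u$ whose leading monomial is infinite and has exactly one path in $\PP_\tau$, for some $\tau\notin\PP_\sigma$. For then \eqref{eq:hardy} gives $\partial_\tau u=\partial_\tau\eps\prec\partial_\tau w$, contradicting $w\in E$.

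Every number $x$ has a closest element in $\T(u)$. Otherwise approximation by successive terms $r\m(u)$ would go on through all the ordinals. But the leading monomials of the errors stay in a set, namely the least one that includes $\supp x$ and includes $\supp\m(u)$ whenever it contains $\LM\m(u)$.

As in Lemma \ref{lem:omega}, we obtain $w_i\in E$ and $z_i\in\T(u)$ with $w_0=|v-z_0|$ and $\log w_i=z_{i+1}\pm w_{i+1}$. Here $1\prec w_{i+1}\preceq\log w_i$, and $\n_i=\LM w_i$ is not a leading monomial of $\T(u)$. If $w_1>\exp_k u$ for all $k$, take $w=\log_kw_1$ of the form $\lambda'+\eps'$.

Otherwise $w_i,z_i\prec\lambda$ for large $i$. For $g\prec\omega$, Fact \ref{fact}(4) gives $g(u)-g(\lambda)\prec1$. Hence $z_i^\uparrow\in\T(\lambda)$ and $\n_i\notin\T(\lambda)$ for large $i$. The field $\T(\lambda)$ is truncation closed and all its infinite paths lie in $\PP_\sigma$. The shortest truncation of $\log\n_i=z_{i+1}^\uparrow\pm w_{i+1}^\uparrow$ outside $\T(\lambda)$ ends at $\n_{i+1}$. By T4, the $\pm\n_i$ eventually form a path $\tau\notin\PP_\sigma$ all of whose side branches lie in $\T(\lambda)$. Take $w=w_i$ with $i$ large.
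\end{proof}

\section{The Ax--Schanuel theorem}

Fix a cardinal $\kappa\geq2^{\aleph_0}$, and let $\F=\T_\kappa$ consist of the omega-series with at most $\kappa$ exponents. Their ranks are below $\kappa^+$, so $\F$ is small. It is a ground field closed under sums of at most $\kappa$ elements. By induction on rank it is closed under derivation and composition.

If $g_1,\dots,g_r\in\T^{>\R}$ and $g_1\notin\F$, there is a $\chi$ with
\begin{equation}\label{eq:sep}
\delta_\chi\omega=0\neq\delta_\chi g_1,\qquad\delta_\chi f(g_i)=f'(g_i)\,\delta_\chi g_i\quad(f\in\F).
\end{equation}
To see this, apply Lemma \ref{lem:twist} to the span of the $\ell_n$ and of the $\gamma(g_i)^\uparrow$, where $\gamma$ is an exponent of $f$ or some $\ell_n$. This span has size at most $\kappa$ as long as $f$ ranges over at most $\kappa$ series, and \emph{\eqref{eq:sep} is asserted, and will be used, only for such a set of series $f$ given in advance}. In particular $\F^{>\R}$ is a group: if the inverse $g_1$ of $f\in\F^{>\R}$ were not in $\F$, applying $\delta_\chi$ to $f(g_1)=\omega$ would give a contradiction. From now on, \textbf{orbit} means orbit of $\F^{>\R}$ unless stated otherwise.

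\subsection{Contact forms}

For $f\in\T$ and $u>\R$ put
\[
\theta_f(u)=d(f(u))-f'(u)\,du,\qquad\theta_f=\theta_f(\omega),
\]
and let $V_u\subseteq\Omega$ be the span of the $\theta_f(u)$ with $f\in\F$. It depends only on the orbit of $u$, because
\begin{equation}\label{eq:change}
\theta_f(g(u))=\theta_{f\circ g}(u)-f'(g(u))\,\theta_g(u).
\end{equation}
If $D$ kills $\theta_f(u)$ and $\theta_{f'}(u)$, then $L_D\theta_f(u)=Du\cdot\theta_{f'}(u)$.

\begin{prop}\label{prop:torsion}
If a $\T$-linear combination $\theta$ of the $\theta_f$ is torsion for $\partial$ in $\Omega$, then $\theta=0$ in $\Omega$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:omega} we have $P(L_\partial)\theta=\sum a_i\rho_{\gamma_i}$ in $\Omega^1(\T)$, for a non-zero operator $P$ over $\T$. Put $\xi(\chi)=\gen{\theta,\delta_\chi}$. The bracket $[\partial,\delta_\chi]$ is compatible with $\exp$, so it kills every $\theta_f$. Hence $P(\partial)\xi(\chi)=\sum a_i\chi(\gamma_i^\uparrow)$. Since $\ker P(\partial)$ has finite dimension over $\R$, all the $\xi(\chi)$ lie in one finite-dimensional real vector space.

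Let $X$ be the space of those $\chi$ that vanish on all $\ell_n$ with $n\geq1$. On $X$, each coefficient of the series $\xi(\chi)$ has the form $\chi(\gamma)$, by the summability of $\PP_0$. Finitely many coefficients determine $\xi(\chi)$, so $\xi(\chi)=\sum_ic_i\chi(\beta_i)$ on $X$, a finite sum. Subtracting $\sum c_i\rho_{\beta_i}$ from $\theta$, we may assume that $\xi=0$ on $X$.

Write $\theta=\sum g_i\,df_i$. Consider the summable family of products $w$ of a term of $g_i$ and the weight of a path of $\PP_0$ in $f_i$, and let $\gamma_w$ be the last exponent of that path. We know that $\sum w\,\chi(\gamma_w)=0$ for all $\chi\in X$. So each coefficient of the form $\sum w\otimes\gamma_w$ lies in the span of the $\ell_n$, $n\geq1$. Given $\psi\in X$, let $E_\psi$ be the strongly linear map with $E_\psi\m=\psi(\log\m)\m$. The linear map $\gamma\mapsto\psi(\gamma)-E_\psi\gamma$ kills this span, whence
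\[
\sum_w w\,\psi(\gamma_w)-\sum_w w\,E_\psi\gamma_w=0 .
\]
The second sum is the part of the first that comes from paths with at least two terms. What remains is $\sum g_iE_\psi f_i$, which is $\theta$ with $\psi$ applied to its coefficients. As $\psi$ is arbitrary, $\theta=\sum_{n\geq0}b_n\,d\ell_n/\ell_n$ for a summable family $(b_n)$.

For $n\geq1$ choose $\chi_n$ with $\chi_n(\ell_n)=1$ and $\chi_n(\ell_i)=0$ for $i\neq n$, and put $\xi_n=\xi(\chi_n)$. Then $\xi_n=\sum_{i<n}b_i\,\ell_{i+1}\cdots\ell_{n-1}$, so
\[
\xi_{n+1}=\ell_n\xi_n+b_n .
\]
If infinitely many $\xi_{n+1}$ were non-zero, infinitely many would have the same leading monomial $\m$. Since $\m$ occurs in only finitely many $b_n$, we would have $\m/\ell_n\in\supp\xi_n$ for infinitely many $n$. This is an increasing sequence in the support of a finite-dimensional space, which is impossible. So almost all $b_n$ vanish, and $\theta=b\,d\omega$ in $\Omega$. Finally $b=\gen{\theta,\partial}=0$.
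\end{proof}

\begin{cor}\label{cor:torsion}
Let $E\subseteq\F$ be an f-closed field containing $\omega$ and closed under $\log$ and $\partial$. Let $D$ be a derivation that takes real values on the $\rho_x$ and kills $\theta_f(u)$ for $f\in E$. Let $\zeta\in\Omega$ be a non-zero combination of these forms. Then $\zeta$ is torsion for $D$ if and only if $Du=0$.
\end{cor}

\begin{proof}
If $Du=0$, then $L_D\theta_f(u)=0$, so $\zeta$ is torsion. Suppose $Du\neq0$. The $\theta_f$ involved in $\zeta$ generate a torsion-free module over the skew principal ideal domain $E[\partial]$. Being finitely generated, it has a basis $\eta_1,\dots,\eta_s$. By Lemma \ref{lem:omega}, linear dependence in $\Omega(E)$ is preserved in both directions by the isomorphism $f\mapsto f(u)$. So the images $\eta_{i,k}$ of the $L_\partial^k\eta_i$ are independent over $\no$, and $L_D\eta_{i,k}=Du\cdot\eta_{i,k+1}$. Each application of $L_D$ thus raises the largest $k$ occurring in $\zeta$.
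\end{proof}

\subsection{Independence of the orbits}

\begin{thm}\label{thm:direct}
The sum of the spaces $V_u$, taken over the distinct orbits, is direct.
\end{thm}

\begin{proof}
Take a relation $\zeta_1+\dots+\zeta_r=0$ with $0\neq\zeta_i\in V_{u_i}$, the orbits distinct and $r\geq2$ minimal. We look for a derivation $D$ with $Du_r=0\neq Du_1$ to which Corollary \ref{cor:torsion} applies at each $u_i$. Given one, an operator $P(L_D)\neq0$ killing $\zeta_r$ does not kill $\zeta_1$, and produces a shorter relation.

If some $u_i$, say $u_1$, is outside $\T(u_r)$, use Proposition \ref{prop:two}. Otherwise $u_i=g_i(u_r)$ with $g_i\in\T$. By Lemma \ref{lem:omega} and linear algebra we may take the coefficients of the relation in $\T(u_r)$. We may then assume $u_r=\omega$ and $u_i=g_i$, with $g_1\notin\F$. Let $\Gamma$ be the group, closed under real powers, generated by the $\ell_n$ and by the monomials on the paths of the finitely many series in the relation. It has size at most $\kappa$, and $E=\R((\Gamma))\subseteq\F$ is closed under $\log$ and $\partial$. Apply \eqref{eq:sep} to the series $f\in\Gamma$. By strong linearity it then holds for all $f\in E$, and we take $D=\delta_\chi$.
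\end{proof}

\begin{thm}\label{thm:AS}
Let $u_1,\dots,u_r>\R$ lie in distinct orbits of $\T^{>\R}$, and let $S_1,\dots,S_r$ be finite subsets of $\T$ containing $\omega$. Then
\[
\dim\bigl(S_1(u_1)\cup\dots\cup S_r(u_r)\bigr)\ \geq\ \sum_{i=1}^r(\dim S_i-1)+\rk(u_1,\dots,u_r),
\]
and $\rk(u_1,\dots,u_r)\geq\min(r,2)$. For all $S_1,\dots,S_r$ there are points at which both inequalities are equalities.
\end{thm}

\begin{proof}
Choose $\kappa$ with all $S_i\subseteq\F$. The forms $\theta_f(u_i)$ with $f\in S_i$ span a space of dimension $\dim S_i-1$. The sum of these spaces is direct, and it is killed by every strongly linear derivation compatible with $\exp$. Modulo this sum, the $du_i$ therefore span a space of dimension at least $\rk(u_1,\dots,u_r)$. The bound on the rank follows from Proposition \ref{prop:two} and \eqref{eq:hardy}.

For equality take $u_i=\lambda+i\omega$, with $\lambda>\T$ log-atomic. The derivations attached to the paths of $\lambda$ and $\omega$ show that the orbits are distinct. The left side is at most $\sum(\dim S_i-1)+\dim\{u_1,\dots,u_r\}$, and the last dimension is at most $\min(r,2)$.
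\end{proof}

\begin{cor}\label{cor:alg}
With $u_1,\dots,u_r$ as above and $f_1,\dots,f_r\in\T\setminus\gen{\omega}$, for every $n$
\[
\trdeg_\R\R\bigl(u_i,\ f_i^{(k)}(u_i):i\leq r,\ k<n\bigr)\ \geq\ rn+\min(r,2).
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:omega} and Proposition \ref{prop:torsion}, the forms $\theta_{f_i^{(k)}}$, $k\in\N$, are independent. So $S_i=\{\omega,f_i,\dots,f_i^{(n-1)}\}$ has dimension $n+1$. Transcendence degree is at least $\dim$.
\end{proof}

\section{Hulls}

We now construct small fields over which contact forms satisfy no unexpected relation, even after one further element is adjoined (Theorem \ref{thm:generic}).

\subsection{Approximating a value}

Let $G$ be convex and let $u\in\R((G))$ be positive infinite. By induction on rank, $f(u)\in\R((G))$ if and only if $\LM\m(u)\in G$ for all $\m\in\supp f$. The $f\in\F$ with this property form a field as in Corollary \ref{cor:torsion}. Closure under $\partial$ follows from the formula by paths.

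\begin{lem}\label{lem:approx}
Let $A$ be a ground field. For each $u\in A^{>\R}$ let $\F_u\subseteq\{f\in\F:f(u)\in A\}$ be a field containing $\R(\omega)$ and closed under $\exp$ and $\log$. Suppose that $\F_{\log u}=\F$ implies $\F_u=\F$, and that some $\F_u\neq\F$. Then there are $v=\lambda+\eps\in A$ as in Fact \ref{fact}(2) and $h\in\F\setminus\F_v$, $h\prec1$, with the following properties.
\begin{enumerate}
\item $\F_v$ contains the proper truncations and the exponents of $h$, and $\F_{v'}=\F$ for every proper truncation $v'\neq0$ of $v$.
\item If $\eps\neq0$, there are a convex subgroup $G$ with $v\in\R((G))$ and a $G$-invariant final segment $\Lambda$ of $\M$ containing $\supp h(v)$ and $\supp h'(v)$. We have $\log\n\preceq G$ for $1\succeq\n\in\Lambda$. If $\Lambda$ has a least coset of $G$, this coset is $G$. Moreover one of the following holds:
\begin{enumerate}
\item for each $\n\in\Lambda$ there is $\m\in\supp h$ with $\m(v)\log^2\m(v)\prec\n$;
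\item $G$ is coinitial in $\Lambda$, and for each $\n\in G$ there is a tail $\delta=v-v'\neq0$ of $\eps$ such that $\eta=|\delta|/\lambda$ satisfies $q_h(v')\delta\preceq\eta^{1/2}$ and $\eta^N\prec\n$ for some $N$.
\end{enumerate}
\item The proper truncations of $h(v)$ lie in $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $v=\lambda+\eps$ of least length with $\F_v\neq\F$. Choose $f\notin\F_v$ of least rank, and then of least length. It has no last term. Our $h$ will be a non-zero tail of $f$ divided by an earlier monomial of $f$, so (1) holds. If $\eps=0$, substitution maps monomials to monomials and (3) is clear. Assume $\eps\neq0$, and let $G_0$ be the convex subgroup generated by $\supp v$.

Suppose that the $\LM\m(v)$, for $\m\in\supp f$, eventually lie in one coset of $G_0$. Take $G=G_0$ and $h$ with $h(v)\in\R((G))$. If $\lambda$ generates $G$, then $q_h\asymp1/\omega$ and (b) holds with $\delta=\eps$. Otherwise choose $\delta$ below all powers of $1/\lambda$, and such that $\n$ and $h(v)$ dominate a power of $\delta$. By Fact \ref{fact}(4), $h(v')\sim h(v)$ and $q_h(v')\preceq\log^2|\delta|$, which gives (b).

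In the remaining case, consider for each tail of $f$ the least $e\leq\infty$ such that all ratios of its monomials are $\preceq\exp_e\omega$. This number is at least $1$ and is eventually constant. Take $h$ from a tail where it has stabilized. Let $G$ be generated by $G_0$ and $\LM\exp_{e-1}v$, or by $G_0$ and all $\LM\exp_nv$ if $e=\infty$. Let $\Lambda$ be the final segment generated by the $\LM\m(v)$ with $\m\in\supp h$. If $e$ is finite, then $\log\m\preceq\exp_{e-1}\omega$ for these $\m$, while every tail has a ratio $\succ\exp_{e-1}\omega$. If $e=\infty$, these $\m$ are coinitial in the monomials of $\T$. Either way $\Lambda$ is $G$-invariant and (a) holds. Also $\log\m(v)$ and $(\log\m)'(v)$ lie in $\R((G))$, so $\m(v)$ and $\m'(v)$ are supported in $G\cdot\LM\m(v)$. If there is a least coset, take the divisor defining $h$ in it.

We call the numbers $h_{\succ\m}(v)$ in case (a) or when $\eps=0$, and the Taylor polynomials $\sum_{i<l}h^{(i)}(v')\delta^i/i!$ in case (b), the \textbf{approximants} of $h(v)$. They lie in $A$ and approximate $h(v)$ beyond any given $\n\in\Lambda$. This proves (3).
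\end{proof}

We also need a form of Hensel's lemma. Some care is required, since an iteration in $\no$ could run through all the ordinals.

\begin{lem}\label{lem:hensel}
Let $b>\R$ and $t(T)=(x_i(T)-f_i(u_i(T)))_{i\leq N}$, with $T\in\no^N$. Suppose that $x_i,u_i$ are power series that are summable at $T=(1/b,\dots,1/b)$, with all terms $\preceq b$ there. Suppose also that $u_i(0)>\R$, $f_i\prec1$ and $f_i(u_i(0))\succeq1/b$. Let $J$ be the Jacobian matrix of $t$. For $T,T'\preceq b^{-10}$ we have
\[
J(T')-J(T)\preceq b^{10}|T'-T|,\qquad t(T')-t(T)-J(T)(T'-T)\preceq b^{10}|T'-T|^2 .
\]
If $J(0)^{-1}\preceq b$ and $t(0)\preceq b^{-30}$, then $t$ has a zero $T\preceq b|t(0)|$.
\end{lem}

\begin{proof}
The estimates follow from Fact \ref{fact}(4), since $q_{f_i}(u_i(T))\preceq b$. Replace $t$ by $J(0)^{-1}t$. On the ball $T\preceq|t(0)|$ we then have $t(T')-t(T)=T'-T+o(|T'-T|)$.

Let $T$ be a point of this ball with $e=|t(T)|\neq0$. Truncate each $f_i$ by keeping the monomials $\m$ with $\m(u_i(T))\succeq e^n$ for some $n$, and let $t^\flat$ be the resulting system. For $T'-T\preceq e$, Fact \ref{fact}(4) gives $\m(u_i(T'))\sim\m(u_i(T))$ for the monomials kept, and for the monomials of their exponents. The same argument with $T$ and $T'$ exchanged gives $t(T')-t^\flat(T')\prec e^n$ for all $n$. By induction on rank, $t^\flat$ maps the points of this smaller ball in a large enough small Hahn field into that field. The ultrametric fixed point theorem \cite{PC} provides a zero $T'$ of $t^\flat$. Either $t(T')=0$, or the truncation of some $f_i$ associated with $T'$ is longer. Repeat, taking a point in the intersection of the balls at limit stages. The process stops, because the truncations form a set.
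\end{proof}

\subsection{Implicit elements}

For a ground field $A$ and a convex subgroup $G$ put
\[
A_G=A\cap\R((G)),\qquad\hat A_G=\{z\in\R((G)):z_{\succ\n}\in A\text{ for all }\n\in G\}.
\]
The elements of $\hat A_G\setminus A$ are next over $A$, with support coinitial in $G$. The field $\hat A_G$ is f-closed and closed under $\log$, because truncating the $\eps_i$ at $\n$ changes an $(R,\{1\})$-sum by at most a fixed multiple of $\n$. By Lemma \ref{lem:coeff}, elements of $\hat A_G$ with differentials independent over $\Omega^1(A_G)$ remain so over $\Omega^1(A)$. Therefore
\begin{equation}\label{eq:disj}
\Omega^1(A)\cap\Omega^1(\hat A_G)=\Omega^1(A_G).
\end{equation}

Suppose that $A$ is \textbf{$\F$-closed}, meaning that $f(u)\in A$ for $f\in\F$ and $u\in A^{>\R}$. Call $(f,u)$ a \textbf{$G$-pair} if $f\in\F$, $u\in\hat A_G$ and $f(u)\in\R((G))$. Then $f(u)\in\hat A_G$, by Fact \ref{fact}(4) at the truncations of $u$.

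\begin{defn}
An element $z\in\hat A_G$ is \textbf{implicit} over $A$ if $dz$ lies in the span of $\Omega(A_G)$ and the forms $\theta_f(u)$ of $G$-pairs. A \textbf{hull} is an $\F$-closed ground field that contains all elements implicit over it.
\end{defn}

The forms $\rho_{\log x}$ with $x\in\hat A_G$ lie in $\Omega^1(A_G)$. So by Lemma \ref{lem:omega}, relations in $\Omega(\hat A_G)$ modulo $\Omega(A_G)$ may equally be read in $\Omega^1$.

\begin{lem}\label{lem:hull}
Let $\nu\geq\kappa$ bound the sizes of the supports in a ground field $A$. There is a least hull containing $A$. It has size at most $|A|^\nu$ and is reached by adjoining next elements one after another. The field $\F$ is a hull.
\end{lem}

\begin{proof}
If the current field is not $\F$-closed, adjoin the number $h(v)$ of Lemma \ref{lem:approx}. Otherwise adjoin an implicit element. We check that all supports keep size at most $\nu$. The process then stays in the closure of $A$ under $\exp$, $\log$, real multiples and sums of at most $\nu$ terms, which has size at most $|A|^\nu$.

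Only an implicit $z$ needs attention. Its relation involves finitely many $a\in A$ and finitely many $G$-pairs $(f,u)$. Consider the monomials of these $a$ and of the numbers $\gamma(u)^\uparrow\in A$, where $\gamma$ is an exponent of $f$ or an $\ell_n$ with $n\geq1$, together with the monomials $\exp(\gamma(u)^\uparrow)$. There are at most $\nu$ of them. If a linear form $\psi$ kills their logarithms, then by the chain rule the derivation $E_\psi:\m\mapsto\psi(\log\m)\m$ kills the $da$ and the $\theta_f(u)$. Hence it kills $z$, and $\log\supp z$ lies in the span of those logarithms. The case $\nu=\kappa$ gives the assertion about $\F$.
\end{proof}

\begin{lem}\label{lem:system}
Let $z\in\hat A_G$ be implicit over $A$. There are $G$-pairs $(f_i,u_i)$, $i\leq N$, with $f_i\prec1$ and $u_i\notin A$, such that the forms $\theta_i=\theta_{f_i}(u_i)$ are independent modulo $\Omega(A_G)$, and $dz$, the $du_i$ and the $df_i(u_i)$ lie in $\Omega(A_G)+\sum\no\,\theta_i$. Any two of the $u_i$ are equal or lie in distinct orbits.
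\end{lem}

\begin{proof}
By \eqref{eq:change}, $dz\equiv\sum\zeta_l$ modulo $\Omega(A_G)$, where each $\zeta_l\neq0$ is a combination of forms of $G$-pairs at a point $v_l$, and the $v_l$ lie in distinct orbits outside $A$. Let $D$ be a linear map on $\Omega$ that kills $\Omega(A_G)$ and the forms of all $G$-pairs at these points. Then $Dz=0$, so $\sum\zeta_l$ is torsion for $D$. By Theorem \ref{thm:direct} each $\zeta_l$ is torsion, and by Corollary \ref{cor:torsion} we get $Dv_l=0$. Thus $dz$ and the $dv_l$ are combinations of finitely many such forms modulo $\Omega(A_G)$. Keep an independent subfamily. Replacing $f_i$ by $1/f_i$, or subtracting a real number, makes it infinitesimal.
\end{proof}

\subsection{Differentiating with respect to a next element}

The derivation constructed below is not strongly linear, since it kills every term of $y$ but not $y$. A lower bound on supports and an upper bound on sizes take the place of strong linearity.

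\begin{prop}\label{prop:deriv}
Let $A$ be a hull and let $y$ be next over $A$. There are a hull $B\supseteq A\gen{y}$ and a derivation $D$ on $B$ that kills $A$, is compatible with $\exp$ and with all $f\in\F$, and satisfies $Dy=1$. Moreover $Dx\neq0$ for every $x\in B$ that has $y$ as a truncation. If $y\in\hat A_G$, then $B\supseteq\hat A_G$, and $z\prec G$ implies $Dz\prec G$ for $z\in B$.
\end{prop}

\begin{proof}
Let $\GG$ be the family of convex subgroups $G$ such that a non-zero tail of $y$ is supported in one coset of $G$. If its support is coinitial in that coset for some $G$, call this group $G_*$. It is then the least member of $\GG$. We are free to replace $y$ by a tail divided by a monomial of $A$, rescaling $D$ accordingly. Put
\[
I=\{x:\p x\preceq1\text{ for some }\p\in\supp y\}.
\]
Given a derivation $D$ on a truncation closed field $B$, call $z\in B$ \textbf{regular} if
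\begin{enumerate}
\item[(R1)] $\supp(\p\,Dz_{\succ\n})\succ\n$ for all $\n\in\M$ and $\p\in\supp y$;
\item[(R2)] $D(z_{\preceq\n}/\n)\in I$ for all monomials $\n\in B$;
\item[(R3)] the derivatives of the truncations of $z$ are supported in $B$.
\end{enumerate}
We build increasing ground fields $B$, with $D$ killing $A$ and compatible with $\exp$, such that:
\begin{enumerate}
\item[(i)] all elements of $B$ are regular;
\item[(ii)] no monomial $\n\in B$ has $D\n$ comparable to a monomial of $A$;
\item[(iii)] $B_G=A_G$ for $G\notin\GG$, and $B_{G_*}=\hat A_{G_*}$ if $G_*$ exists.
\end{enumerate}
For $\gamma\succ1$, (R2) applied to $1/\gamma$ gives $D\gamma\in\gamma^2I$. Hence for monomials $\n\in B$ and $z\in B$,
\begin{equation}\label{eq:bound}
z\preceq\n\ \Longrightarrow\ Dz\in\n(1+\log^2\n)I .
\end{equation}

\emph{Explicit closure.} Suppose that we adjoin regular next elements whose $G$-coefficients comply with (iii). We claim that (i)--(iii) pass to the explicit closure. Products of regular elements are regular by \eqref{eq:prod} and Leibniz' rule. For an $(R,\{1\})$-sum use Lemma \ref{lem:trunc} and induction. Such a sum can be differentiated termwise, as it involves finitely many variables. This gives $\supp(\p Dz^+)\succ\n$, and $D(z^-/\n)\in I$ when $\n\in B$. So regularity passes to the f-closure, and (iii) does too, by Lemma \ref{lem:coeff}.

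Now adjoin the monomials $\n=e^\gamma$ with $\gamma\in B\cap\J$, putting $D\n=\n D\gamma$. They satisfy (R1) because $\supp(\p D\gamma)\succ1$. Condition (R2) persists because $D\n\in\n\gamma^2I\subseteq I$ when $\n\prec1$. If $\n$ is new, (R3) for $\gamma$ shows that $D\n$ is not comparable to any old monomial, which gives (ii). If $\n$ lies in one of the groups in (iii), then $\gamma\in B_G\cap\J\subseteq A$, so $\n$ is not new. This proves the claim.

\emph{First step.} If $G_*$ does not exist, adjoin $y$ with $Dy=1$. Otherwise we may assume $y\in\hat A_{G_*}$. As $y$ is not implicit, there is a derivation of $\hat A_{G_*}$ into itself that kills $A_{G_*}$ and the forms of all $G_*$-pairs, with $Dy=1$. By \eqref{eq:disj} we can extend it by zero on $A$. Adjoin all of $\hat A_{G_*}$. In both cases the new elements are regular.

\emph{Values of omega-series.} Let $\F_u$ consist of the $f$ with $f(u)\in B$ and $Df(u)=f'(u)Du$. If some $\F_u\neq\F$, take $v,h$ from Lemma \ref{lem:approx}. Then $v\notin A$ and $\lambda\in A$, so $\eps\neq0$, and we have $G$ and $\Lambda$. By (iii), $G\in\GG$. Normalize so that $1\asymp y\in\R((G))$. Then $I\preceq G$ elementwise, and $Dv\in\R((G))$ by (R1) and \eqref{eq:bound}. If $G=G_*$ and $\Lambda$ had a least coset, $(h,v)$ would be a $G_*$-pair over $A$, and so $h\in\F_v$. Therefore either $I\preceq b$ for a single $b\in G$, or $\Lambda$ has no least coset.

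For an approximant $z$ put $R=h(v)-z$ and $\dot R=h'(v)Dv-Dz$. In case (a) of the lemma,
\[
R\asymp\m(v),\qquad\dot R=(h_{\preceq\m})'(v)\,Dv\preceq\m(v)\log^2\m(v)\,Dv .
\]
In case (b) we have $I\preceq b$, so $Dv,Dv'\preceq\lambda^2b$. Differentiating the Taylor polynomial shows that $\dot R$ is $Dv$ times the Taylor remainder of order $l-1$ of $h'$, minus $h^{(l)}(v')\delta^{l-1}Dv'/(l-1)!$. Thus
\[
R\preceq\eta^{l/2},\qquad\dot R\preceq\eta^{(l-1)/2}\lambda^2b .
\]
In either case, given $\n\in\Lambda$, we can choose $z$ and a monomial $\n'\in B$ with $\dot R\prec\n$, $R\preceq\n'$ and $\n'(1+\log^2\n')I\prec\n$.

Suppose $h(v)\in B$, and let $c=h'(v)Dv-Dh(v)=\dot R-DR$. By \eqref{eq:bound}, $c\prec\n$ for all $\n\in\Lambda$. By (R1), $\supp c\subseteq\Lambda$. So $c=0$, contradicting $h\notin\F_v$.

Thus $w=h(v)$ is next over $B$, with support coinitial in $\Lambda$. Adjoin it, with $Dw=h'(v)Dv$. Then (R1) holds because $\supp Dw\subseteq\Lambda$. Condition (R3) holds by the formula for $h'$ by paths, since the exponents of $h$ lie in $\F_v$. For (R2) let $\n\in\supp w$. Then $w_{\preceq\n}-R\in B$, and $D(R/\n)=(\dot R-R\,D\log\n)/\n\preceq1$ for a suitable approximant, as $D\log\n\preceq G$. Finally, $\supp w$ has no least coset modulo any group in (iii), so the corresponding coefficients of $w$ already lie in $B$.

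\emph{Implicit elements.} Suppose that all $\F_u=\F$, and let $w\in\hat B_G\setminus B$ be implicit over $B$. Since $A$ is a hull, (iii) gives $G\in\GG$ and $G\neq G_*$. Normalizing as before, we have $I\preceq b\in G$. By (R1) and \eqref{eq:bound}, the $Dw_{\succ\n}$ lie in $\R((G))$ and converge there as $\n$ decreases in $G$. Adjoin $w$, with $Dw$ equal to the limit. Regularity passes to the limit, and (iii) is respected as in the previous step.

After the first step, all the elements adjoined lie in the least hull containing the field obtained there. So the process ends with a hull $B$. Suppose that $x=y+e\in B$ has $y$ as a truncation and that $Dx=0$. Then $De=-1$. Write $e=\n a$ with $a\asymp1$. Since $Da\in I$ and $\n\prec\supp y$, we have $\n Da\prec1$. So $D\n\asymp1$, contradicting (ii). The last assertion follows from (iii) and \eqref{eq:bound}.
\end{proof}

\begin{lem}\label{lem:union}
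The union $A$ of a small chain of hulls $A_\alpha$ is a hull.
\end{lem}

\begin{proof}
Suppose that $z\in\hat A_G\setminus A$ is implicit, and take pairs as in Lemma \ref{lem:system}. Choose an independent tuple $(\nu,\mu)$, with $\nu$ in $A_G$ and $\mu$ in $\hat A_G$, such that $z$, the $u_i$ and the $f_i(u_i)$ lie in $\R((\nu,\mu))$, and the $\theta_i$ form a basis of $\Omega^1(\R((\nu,\mu)))$ modulo the $d\nu_l$. Replacing each $\mu_l$ by $\mu_l(1+T_l)$ in these expansions gives a system $t(T)$ with $t(0)=0$. It satisfies the hypotheses of Lemma \ref{lem:hensel} for some monomial $b\in A_G$.

Choose $\alpha$ such that $A_\alpha$ contains $\nu$, $b$ and a point $\mu(1+T)$ with $T\preceq b^{-30}$. Newton's step from such a point stays in $A_\alpha$, and replaces $T$ by some $T'\preceq|T|^{3/2}$. Since $\mu$ is not in $A_\alpha$, the errors attainable in $A_\alpha$ are coinitial in a convex subgroup $G'\ni b$. Let $y_l$ be the part of $\mu_l/\LM\mu_l$ supported in $G'$. All $y_l$ lie in $(\hat A_\alpha)_{G'}$, and one of them, say $y_1$, is not in $A_\alpha$.

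Apply Proposition \ref{prop:deriv} to $A_\alpha$ and $y_1$. The value of $t$ at the point $(y_l\LM\mu_l)_l$ lies in $B$ and is $\prec G'$, so its derivative is $\prec G'$. The inverse Jacobian is $\preceq b$. By the chain rule $Dy_1\prec G'$, contradicting $Dy_1=1$.
\end{proof}

\begin{thm}\label{thm:generic}
Let $A$ be a hull and $y\in\no$. Then
\[
(\Omega(A)+\no\,dy)\cap\sum_uV_u=\sum_{u\in A}V_u .
\]
\end{thm}

\begin{proof}
Suppose $\zeta_1+\dots+\zeta_r\in\Omega(A)+c\,dy$, where $r\geq1$, $0\neq\zeta_i\in V_{u_i}$, and the $u_i$ lie in distinct orbits outside $A$. A linear map $D$ on $\Omega$ that kills $\Omega(A)$ and all the $V_{u_i}$ satisfies $c\,Dy=0$. So $\sum\zeta_i$ is torsion for $D$, and $Du_i=0$ by Theorem \ref{thm:direct} and Corollary \ref{cor:torsion}. Hence
\begin{equation}\label{eq:alg}
du_1,\dots,du_r\in\Omega(A)+V_{u_1}+\dots+V_{u_r}.
\end{equation}
We build a chain of hulls $A_\alpha$ from $A_0=A$, taking unions at limits. If some $u_i\notin A_\alpha$, apply Lemma \ref{lem:dev} to it. The nested case is impossible. Indeed, the derivation $\partial_\tau$ of the nested path kills $A_\alpha$ and all contact forms, but by \eqref{eq:hardy} it does not kill $u_i$, against \eqref{eq:alg}. So we obtain a next element, and we let $A_{\alpha+1}$ be the hull given by Proposition \ref{prop:deriv}. Its derivation does not kill $u_i$.

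The next elements used are distinct and range over a set depending only on $u_1,\dots,u_r$. So there is a first stage containing all the $u_i$, and it is a successor. The derivation of that stage contradicts \eqref{eq:alg}.
\end{proof}

\section{Definable sets and functions}

\subsection{The language}

Let $\R_{\mathrm{an}}^{\R}$ be the real field with the restricted analytic functions and the real powers.

\begin{defn}\label{def:series}
A \textbf{uniformly convergent series} is an expression $\Phi=\sum_{\alpha\in S}\varphi_\alpha(C)Y^\alpha$, with $S\subseteq\R^n$, together with sets $W$ and $U$ such that:
\begin{enumerate}
\item $W\subseteq\R^p$ is open, the $\varphi_\alpha$ are analytic on $W$, and $W$ and each $\varphi_\alpha$ are definable in $\R_{\mathrm{an}}^{\R}$;
\item $U\subseteq(\no^{>0})^n$ is definable in $\NN_0$ over $\R$;
\item in every infinite sequence of distinct elements of $S$, some $\alpha$ precedes some $\beta$ with $y^\beta\prec y^\alpha$ for all $y\in U$.
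\end{enumerate}
It defines a function on the pairs $(c,y)$ with $y\in U$ and $c$ finite with standard part in $W$.
\end{defn}

The structure $\NN$ is $\NN_0$ with these functions and all omega-series, each extended by zero outside its domain. A formula mentions only series from some $\F=\T_\kappa$, so we use the corresponding small language. Let $M$ be a model of the theory of $\NN$. We assume that $M$ is saturated for a strong limit cardinal larger than the language and the fields we start from. By Lemma \ref{lem:hull}, the fields built below stay smaller than this cardinal.

Let $A$ be a ground field and $j:A\to M$ an embedding for the language of $\R_{\anexp}$. Let $H$ be the convex subgroup generated by the monomials of $A$ whose images are units of $\OO^M$, and let $k=A_H$. Suppose that $c$ is in $k$, $a$ is in $A$, and $(jc,ja)$ is in the domain of $\Phi$. Then the cosets of the $\LM a^\alpha$ modulo $H$ are reverse well-ordered and occur finitely often. Moreover the $\varphi_\alpha(c)$ lie in any field $\R((\mu))\subseteq k$ containing $c$, since the theory of $\R_{\mathrm{an}}^{\R}$ has universal axioms and eliminates quantifiers \cite{Mil}. Extending $\mu$ so as to capture $a$, we see that the \textbf{formal value} $\sum\varphi_\alpha(c)a^\alpha$ exists and lies in $A$. We call $j$ \textbf{admissible} if it always maps this value to $\Phi(jc,ja)$.

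\begin{lem}[Extension]\label{lem:ext}
Let $j:A\to M$ be admissible.
\begin{enumerate}
\item Let $y$ be next or nested over $A$, and let $Y\in M$ realize the corresponding cut over $jA$. Then $j$ has an admissible extension to $A\gen{y}$ sending $y$ to $Y$.
\item Let $G\supsetneq H$ and let $x$ be a finite tuple in $\hat A_G$. There are a subtuple $w$ of $x$ with entries outside $A$, and proper truncations $v$ of $w$, with the following property. Each $x_i$ is the formal value of a series $\Phi_i(c,a,w-v)$, with $c$ in $k$, $a$ in $A$, natural exponents in $w-v$, and all terms bounded by an element of $G$. Whenever each $W_l\in M$ realizes the cut corresponding to $w_l$, some admissible extension of $j$ to $A\gen{x}$ sends $w$ to $W$ and each $x_i$ to $\Phi_i(jc,ja,W-jv)$.
\end{enumerate}
\end{lem}

The proof is given in Section \ref{sec:ext}.

\subsection{Good embeddings}

A \textbf{pair in $A$} is a pair $(f,u)$ with $f\in\F$, $u>\R$ and $u,f(u)\in A$. We say that $j$ \textbf{preserves} it if either $ju\in\OO^M$ or $j(f(u))=f(ju)$. Put $Z(A)=\Omega(A)\cap\sum_uV_u$.

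\begin{defn}
An admissible $j:A\to M$ is \textbf{good} if it preserves all pairs in $A$, and their forms $\theta_f(u)$ span $Z(A)$.
\end{defn}

For a hull the second condition holds by Theorem \ref{thm:generic}.

\begin{lem}\label{lem:good}
Let $j:A\to M$ be good, with an admissible extension $j':A'\to M$. Suppose that $Z(A')$ is spanned by $Z(A)$ and the forms of some pairs $(f_i,u_i)$ in $A'$ preserved by $j'$. Suppose that each orbit contains at most one of the points $u_i$, and that this point is in $A$ if the orbit meets $A$. Then $j'$ is good.
\end{lem}

\begin{proof}
Consider an orbit meeting $A'$. Choose $v\in A'$ in it, equal to some $u_i$ if possible, and otherwise in $A$ if possible. We may assume $j'v\notin\OO^M$. Let $E$ be the set of $g\in\F$ with $g(v)\in A'$ and $j'(g(v))=g(j'v)$. It is a field closed under $\exp$ and $\log$.

It is also f-closed. Indeed, an independent tuple in $E$ may be replaced by power products $\mu$ with $\mu_i>\R$ and $\log\mu_i\succ\log\mu_{i+1}$. The series of $\R((\mu))$ converge uniformly on the set defined by these conditions, and that set contains $\mu(u)$ for every $u>\R$. So admissibility applies.

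By Theorem \ref{thm:direct} and \eqref{eq:change}, $Z(A')\cap V_v$ is spanned by forms $\theta_g(v)$ with $g\in E$. If $f(v)\in A'$, we get $df(v)\in\Omega(E(v))$, and so $f\in E$ by Lemma \ref{lem:omega}. Thus all pairs at $v$ are preserved, and by associativity so are all pairs in its orbit.
\end{proof}

\begin{prop}\label{prop:tohull}
A good embedding $j:A\to M$ extends to a good embedding of the least hull containing $A$.
\end{prop}

\begin{proof}
Goodness passes to unions of chains, so it suffices to make one proper extension inside the hull.

Suppose that $A$ is not $\F$-closed. Apply Lemma \ref{lem:approx} with $\F_u=\{f:f(u)\in A\}$, so that $h(v)$ is next over $A$. If $jv\in\OO^M$, send $h(v)$ to any element of the corresponding cut. Otherwise note that the error bounds for the approximants are first order properties of $\NN$, and that the approximants involve only pairs in $A$. So $h(jv)$ lies in that cut, and we send $h(v)$ to it. Since $\Omega(A\gen{h(v)})=\Omega(A)+\no\,\theta_h(v)$, the extension given by Lemma \ref{lem:ext}(1) is good by Lemma \ref{lem:good}.

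Now let $A$ be $\F$-closed and let $z\in\hat A_G\setminus A$ be implicit. Take pairs as in Lemma \ref{lem:system}, and let $x$ list the $u_i$ and the $f_i(u_i)$. Its entries are implicit, $z\in A\gen{x}$, and $\Omega(A\gen{x})=\Omega(A)+\sum\no\,\theta_i$. By Lemma \ref{lem:good} we need an admissible extension preserving these pairs. Those with $u_i\preceq H$ impose no condition. If $G\subseteq H$, any extension will do. Otherwise discard them, and take $w,v$ and the $\Phi_i$ from Lemma \ref{lem:ext}(2).

Termwise differentiation gives $\theta_i\equiv\sum_lJ_{il}\,dw_l$ modulo $\Omega^1(A)$, with $J_{il}\preceq G$. By \eqref{eq:disj} there are derivations that kill $A$, are dual to the $\theta_i$, and map $\hat A_G$ to itself. Their values on $w$ form a right inverse of $J$. Truncating it, we get a matrix $Q$ over $A_G$ with $JQ-1\prec H$.

Fix a tuple $W^0$ in the cuts of $w$, and put $W=W^0+(jQ)T$. The conditions to be met form a system $t(T)=0$ in $M$ of the shape in Lemma \ref{lem:hensel}. Apply Fact \ref{fact}(4) to $f_i$ and $f_i'$ at the truncations of $u_i$, where pairs are preserved. This shows that $t(0)$ is smaller than the image of every monomial of $A_G$, and that the Jacobian at $0$ is the identity modulo the maximal ideal of $\OO^M$. So the hypotheses of Lemma \ref{lem:hensel} hold, with $b$ the image of a large monomial of $A_G$. For our system that lemma is a first order statement, so it holds in $M$. The zero it gives keeps $W$ in the same cuts, and Lemma \ref{lem:ext}(2) yields the extension.
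\end{proof}

\begin{prop}\label{prop:bf}
Let $A$ be a hull, and let $j_1:A\to M_1$ and $j_2:A\to M_2$ be good embeddings into saturated models, with $j_1^{-1}(\OO^{M_1})=j_2^{-1}(\OO^{M_2})\neq A$. Suppose that $x_1\in M_1$ and $x_2\in M_2$ have corresponding types over $A$ in the language of $\NN_0$. Then they have corresponding types in the language of $\NN$. In particular $j_2j_1^{-1}$ is elementary.
\end{prop}

\begin{proof}
By Fact \ref{fact}(1), $j_2j_1^{-1}$ is elementary for $\NN_0$, so every $x_1$ has such a partner $x_2$, and conversely. We extend $j_1,j_2$ to a pair of the same kind that sends one element to $x_1$ and $x_2$. Such pairs then form a back-and-forth system, which proves the proposition. They preserve omega-series by goodness. They preserve the uniformly convergent series by admissibility, after Taylor expansion of the $\varphi_\alpha$ at a point of $k$.

We may assume $x_1\notin j_1A$. Choose $x\in\no$ in the corresponding cut over $A$, and apply Lemma \ref{lem:dev} to get $y$. The same translations and logarithms take $x_1,x_2$ to elements $Y_1,Y_2$ in the cuts corresponding to $y$. Extend both embeddings to $A\gen{y}$ by Lemma \ref{lem:ext}(1). Since $\Omega(A\gen{y})=\Omega(A)+\no\,dy$, Theorem \ref{thm:generic} gives $Z(A\gen{y})=Z(A)$. So both extensions are good by Lemma \ref{lem:good}, and they extend to the least hull $B\supseteq A\gen{y}$.

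By Fact \ref{fact}(2), the preimage of $\OO^{M_i}$ in $B$ is determined by the log-atomic elements it contains. Those of $B$ are definable from $A\cup\{y\}$ in $\no_{\anexp}$. So the two preimages agree, by the choice of $x_2$.
\end{proof}

\begin{thm}\label{thm:main}
The structure $\NN$ is model complete, weakly o-minimal and exponentially bounded, and $\T$ is an elementary substructure. A function $\no^{>\R}\to\no$ is definable in $\NN$ with real parameters if and only if it is an omega-series.
\end{thm}

\begin{proof}
Let $X\subseteq\no$ be definable over a hull $A\ni\omega$. The inclusion of $A$ into a saturated elementary extension is good. By Proposition \ref{prop:bf} and compactness, $X$ is definable over $A$ in $\NN_0$. By Fact \ref{fact}(1) it is a finite union of convex sets, and it meets $A$ if it is not empty. So $\NN$ is weakly o-minimal, and $A$ is an elementary substructure for the language attached to $\kappa$. Taking $A=\T_\kappa$ for all $\kappa$ shows that $\T$ is elementary.

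Let $F$ be a unary function definable over $A$, and let $\lambda>A$ be log-atomic. Then $F(\lambda)$ lies in the least hull containing $A\gen{\lambda}$, in which the $\exp_n\lambda$ are cofinal. So $|F|<\exp_n$ at $\lambda$ for some $n$, and hence at every point above $A$.

For $u>\OO^M$, the map $f\mapsto f(u)$ is a good embedding $\F\to M$, since the identities required hold at every $u\in\no^{>\R}$. So all positive infinite numbers have the same type over $\R$. If $F:\no^{>\R}\to\no$ is definable over $\R$, then $f:=F(\omega)$ lies in $\T$. The formula $F(u)=f(u)$ holds at $\omega$, and therefore everywhere.

Finally let $M_1\subseteq M_2$ be models. Passing to an elementary extension of the pair, we may assume both saturated. Starting from an embedding $\F\to M_1$ as above, the proof of Proposition \ref{prop:bf} puts any finite tuple of $M_1$ in the image of a good embedding of a hull. The inclusion $M_1\subseteq M_2$ is elementary for $\NN_0$, so this embedding is also good as a map to $M_2$. By Proposition \ref{prop:bf} the tuple has the same type in both models.
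\end{proof}

\begin{rem}\label{rem:restricted}
Consider the reduct consisting of $\no_{\anexp}$ and the restrictions of omega-series to half-lines $(a,+\infty)$ with $a>\R$. Good embeddings that fix $a$ preserve these functions, whatever the preimage of $\OO^M$. So for this reduct the proof of Proposition \ref{prop:bf} only needs $x_1$ and $x_2$ to lie in the same cut. By compactness, the reduct is o-minimal.
\end{rem}

\section{Proof of the extension lemma (Lemma \ref{lem:ext})}\label{sec:ext}

\subsection{Series at a point}

We consider pairs $(P,j)$ of the following kind. The field $P\supseteq\R$ is small and truncation closed, and its group of monomials $\Gamma$ is closed under real powers. The map $j:P\to M$ is an ordered field embedding over $\R$ that respects these powers. With $H$ defined as before, $k=P\cap\R((H))$ is a substructure of $\no_{\anexp}$, and $j$ embeds it as such. The \textbf{size} of a number is the coset of its leading monomial modulo $H$. We compare sizes by $\ll$ and $\lesssim$.

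Let $a$ be a positive tuple with leading monomials in $\Gamma$. A \textbf{series at $a$} is an expression $\sum c_\alpha Y^\alpha$ with $c_\alpha=\varphi_\alpha(c)$, where $c$ is in $k$ and $(jc,j\LM a)$ lies in the domain of a uniformly convergent series $\sum\varphi_\alpha(C)Y^\alpha$. We can enlarge $U$ by multiplying coordinates by units of $\OO$, so only the sizes of the $a_i$ matter. The condition on $jc$ just says that $c$ satisfies the definition of $W$, because its distance from the complement then lies in $k^{>0}$. A variable with natural exponents may also be given negative values.

Such a series has a formal value at $a$, and a value in $M$ at every tuple of the corresponding sizes. The latter depends only on the coefficients $c_\alpha$. Indeed, take an analytic cell in $W$, defined over $\R$ and of least dimension among those containing $c$. Every definable analytic function on $W$ that vanishes at $c$ vanishes on the whole cell. So all cancellations among coefficients hold on a single definable set containing $jc$.

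Series at $a$ are closed under sums, products, subseries and termwise derivatives. Each has finitely many terms of largest size. If all its terms are $\ll1$, then after shrinking $U$ they are all infinitesimal on $U$, since each is dominated there by one of finitely many. A series is \textbf{normal} if it has exactly one term of largest size. By the binomial formula and Higman's theorem \cite{Hig}, normal series with positive values can be substituted into any series at those values. The result is a series with the expected values, both formally and in $M$.

Call $(P,j)$ \textbf{complete} if the formal values of all series at tuples of $P$ lie in $P$, and $j$ maps them to the values in $M$. We also consider the following property.
\begin{enumerate}
\item[(N)] For every series $\Phi(Y,Z)$ at a tuple $(a,e)$ of $P$, there are a tuple $b$ of $P$ and normal series $\Psi$ at $b$ with $\Psi(b)=a$, such that $\Phi(\Psi,Z)$ is zero or its terms of largest size have distinct exponents in $Z$.
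\end{enumerate}

Given only $k$, $\Gamma$ and the restrictions of $j$ to them, write $\Gamma=(\Gamma\cap H)\times\Gamma'$. Every non-zero series at an independent tuple of $\Gamma'$ is normal. So the formal values of these series form a complete field $P(k,\Gamma)$ satisfying (N).

\subsection{Adjoining a pseudo-limit}

The following argument is an analytic version of Kaplansky's \cite{Kap}.

\begin{lem}\label{lem:imm}
Let $(P,j)$ be complete and satisfy {\rm(N)}. Let $y\notin P$ have all proper truncations in $P$, and suppose that its terms have no least size. Let $Y\in M$ be such that, for every proper truncation $v$, the size of $Y-jv$ corresponds to that of $y-v$. Consider the formal values of the series at tuples $(a,y-v)$, with $a$ in $P$ and natural exponents in the last variable. They form a complete field satisfying {\rm(N)}, with the same $k$ and $\Gamma$, on which $j$ extends by $y\mapsto Y$. Each non-zero element is the value of a normal such series whose largest term does not involve the last variable.
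\end{lem}

\begin{proof}
Consider a series at $(a,y-v,e)$, with $a,e$ in $P$. Denote the last two groups of variables by $X$ and $Z$, and let $a_{l,\nu}\in P$ be the value of the coefficient of $X^lZ^\nu$. Apply (N), treating $(X,Z)$ as the second group. Suppose that the result is not zero. Then finitely many of the numbers $a_{l,\nu}(y-v)^le^\nu$ have the largest size, and they correspond to the largest terms. Let $d(v)$ be the greatest $l$ among them.

Pass to a truncation $v'$ with $y-v'\ll y-v$, by substituting $X=(v'-v)+X'$. The new coefficients are
\[
a'_{l,\nu}=\sum_{i\geq l}\binom il a_{i,\nu}(v'-v)^{i-l}.
\]
The largest contributions with $l=d(v)$ keep their leading terms, and they now dominate all those with greater $l$. So $d(v')\leq d(v)$. Choose $v$ with $d=d(v)$ minimal. We claim that $d=0$.

Otherwise take $\nu$ such that $(d,\nu)$ contributes the largest size, and put
\[
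g(X)=\partial_X^{d-1}\sum_la_{l,\nu}X^l=\sum_lg_lX^l .
\]
At $X=y-v$, every term of degree at least $2$ is $\ll g_1X$. So $g(X_1)-g(X_2)\sim g_1(X_1-X_2)$ for distinct $X_1,X_2\lesssim y-v$. Since $d(v')=d$, we have $g(v'-v)\lesssim g_1(y-v')$ for all $v'$ as above. In particular $\xi_0=-g_0/g_1$ has the size of $y-v$.

Put $X=\xi_0(1+X_0)$ and solve $g=0$ for $X_0$ by formal iteration. The solution is a power series in the terms of $\sum_{l\geq2}g_l\xi_0^{l-1}/g_1$, which are all $\ll1$. By Higman's theorem it is a series at a tuple of $P$. So $g$ has a root $\xi\in P$, and $\xi-(v'-v)\lesssim y-v'$ for all $v'$. Then $y$ is a truncation of $v+\xi\in P$, a contradiction.

Thus the series can be rewritten so that it is zero, or its largest terms are free of $X$ and have distinct exponents in $Z$. The rewriting changes neither its formal value nor its value in $M$. Without $Z$, this shows that the extension of $j$ is well defined and order preserving, and gives the normal forms. Substituting normal forms then gives the field property, completeness and (N). The leading parts lie in $P$, so $k$ and $\Gamma$ do not change.

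For truncation closure let $R=P[y]$. Write each entry of $(a,y-v)$ as $c\m(1+\eps)$, with $c\in k$, $\m\in\Gamma$, $\eps\in R$ and $\eps\ll1$. Our formal value becomes an $(R,H)$-sum. The sums derived from it in Lemma \ref{lem:trunc} are again values of series at tuples of $R$, so they lie in our field.
\end{proof}

Every complete $P$ is reached from $P_0=P(k,\Gamma)$ by a chain $(P_\alpha)$ of such extensions. At each stage adjoin an element $y_\alpha\in P\setminus P_\alpha$ of least length. Its terms have no least size, because $k\subseteq P_\alpha$. In particular, every complete field satisfies (N).

\subsection{Enlarging the coefficients and the monomials}

\begin{lem}\label{lem:enlarge}
Let $(P,j)$ be complete. Let $\tilde k\supseteq k$ and $\tilde\Gamma\supseteq\Gamma$, with extensions of $j$, be data as required for $P(\tilde k,\tilde\Gamma)$. Then $P$ and $P(\tilde k,\tilde\Gamma)$ have a common complete extension with coefficients $\tilde k$ and monomials $\tilde\Gamma$.
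\end{lem}

\begin{proof}
Start from $\tilde P_0=P(\tilde k,\tilde\Gamma)$ and adjoin the same $y_\alpha$, with the same images. We must check that $y_\alpha\notin\tilde P_\alpha$. By construction, each element of $\tilde P_\alpha$ is the value of a series with coefficients $\varphi_\beta(\tilde c)\in\tilde k$ at a tuple from $P_\alpha\cup\tilde\Gamma$. Write $\tilde\Gamma=(\tilde\Gamma\cap\tilde k)\times\Gamma'\times\Gamma''$, and suppose that $y_\alpha$ is such a value.

The terms with a non-trivial factor in $\Gamma''$ contribute nothing to $y_\alpha$, so $y_\alpha=\sum\varphi_\beta(\tilde c)b^\beta$ with $b$ in $P_\alpha$. For each monomial of $\Gamma'$, comparing coefficients gives an equation over $k$ that is linear in finitely many $\varphi_\beta(\tilde c)$. Take an analytic cell over $k$, inside the domain of the $\varphi_\beta$ and of least dimension among those containing $\tilde c$. All these equations hold on the whole cell, hence at a point $c$ of it with coordinates in $k$. So $y_\alpha=\sum\varphi_\beta(c)b^\beta\in P_\alpha$, a contradiction.
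\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ext}]
(1) The pair $(A,j)$ is complete. Put $B=A\gen{y}$. If $y$ is next and its terms have no least size, first adjoin it by Lemma \ref{lem:imm}. If $y$ is next and there is a least size, we may replace it by a tail divided by a monomial, and assume $y\in\R((H))$. If $y$ is nested, define $Y_i$ by $Y_0=Y$ and $\log Y_i=jz_i\pm Y_{i+1}$. Dropping finitely many indices, we may assume that all or none of the $Y_i$ lie in $\OO^M$.

If all do, let $\tilde H$ be the convex subgroup generated by $H$ and the $\exp_ny$. In all other cases let $\tilde H=H$. Then $\tilde k=B_{\tilde H}$ is a ground field. By o-minimality and saturation, $j|_k$ extends to an embedding of $\tilde k$ that sends $y$ to $Y$ if $y\in\tilde k$. Its image lies in $\OO^M$. Let $\tilde\Gamma$ be generated by $\Gamma$, the monomials of $\tilde k$ and, in the nested case, the real powers of the $y_i$. The induced map on $\tilde\Gamma$ preserves the order, since each $Y_i$ realizes the cut of $y_i$ and $Y_{i+1}\prec Y_i$. Apply Lemma \ref{lem:enlarge}.

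Now repeat the following. If $B$ contains a next element over the current field $P$, its terms have no least size, as $\tilde k\subseteq P$. Adjoin it by Lemma \ref{lem:imm}, choosing its image by saturation. If there is none, then $P$ is f-closed. Adjoin the monomials $e^\gamma$, for $\gamma\in P\cap\J$, by Lemma \ref{lem:enlarge}, with images $e^{j\gamma}$. The process ends with a complete pair $(B,j)$.

This $j$ commutes with $\log$: on monomials and on $\tilde k$ by construction, and on $1+\eps$ with $\eps\ll1$ by completeness. It commutes with a restricted analytic function $F$ because, for $c$ in $\tilde k$ and $\eps\ll1$, the expansion $F(c+\eps)=\sum F^{(L)}(c)\eps^L/L!$ is a series at $\eps$. So $j$ is admissible.

(2) Adjoin the entries of $x$ one at a time by Lemma \ref{lem:imm}, skipping those already present, and let $w$ list those adjoined. The resulting field depends only on sizes, and hence not on $W$. Substituting the normal forms into one another, and passing to common truncations $v$, gives the series $\Phi_i$. Their terms are $\lesssim x_i$, so they are bounded in $G$. For each $W$, continue to $A\gen{x}$ as in (1).
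\end{proof}

\end{document}
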